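\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\CC}{\mathbf C}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\I}{\mathcal I}
\newcommand{\K}{\mathcal K}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\Pic}{\operatorname{Pic}}

\theoremstyle{plain}
\newtheorem{theoremalpha}{Theorem}
\renewcommand{\thetheoremalpha}{\Alph{theoremalpha}}
\newtheorem{corollaryalpha}[theoremalpha]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\begin{document}

\title[BGG bundles and a bound for the irregularity]{BGG Bundles, Focal Points, and a Bound for the Irregularity of Compact K\"ahler Manifolds}
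\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Let $X$ be a compact connected K\"ahler manifold of dimension $d\ge 1$ and irregularity $q$. An \emph{irregular fibration} of $X$ is a surjective morphism with connected fibres onto a normal analytic variety $Z$ with $0<\dim Z<d$, whose smooth models have maximal Albanese dimension. When there is no such fibration, Pareschi--Popa \cite{PP} and Lazarsfeld--Popa \cite[Theorem C]{LP} proved the Castelnuovo--de Franchis inequality
\[
\chi(\omega_X)\ \ge\ q-d .
\]
The right-hand side is the codimension of the Albanese image. So the inequality leaves room for manifolds of arbitrarily large dimension having, say, $q-d=2$ and $\chi(\omega_X)=3$. We show that this cannot happen: once the codimension is at least two, the Euler characteristic bounds both $q$ and $d$.

\begin{theoremalpha}\label{A}
Suppose that $X$ has no irregular fibrations and that $q\ge d+2$. Then
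\[
q\ \le\ 1000\,\chi(\omega_X)^3 .
\]
\end{theoremalpha}

\noindent
In other words, when $q>1000\,\chi(\omega_X)^3$ the bound $q-d\le\chi(\omega_X)$ improves to $q-d\le1$. Theta divisors show that this conclusion is optimal, and their products show that one needs a hypothesis on fibrations. The theorem contains Conjecture 3.9 of \cite{LP}, which predicts that $q-d<\chi(\omega_X)$ if $\chi(\omega_X)\ge2$ and $q\gg\chi(\omega_X)$. We prove it for maps to arbitrary complex tori (Theorem \ref{general}), and so obtain a statement about subvarieties with any singularities.

\begin{corollaryalpha}\label{B}
Let $Y$ be an irreducible subvariety of a simple abelian variety of dimension $g$, with $0<\dim Y\le g-2$. Then a desingularization $X$ of $Y$ satisfies $\chi(\omega_X)\ge\frac1{10}\,g^{1/3}$.
\end{corollaryalpha}

The proof uses the BGG bundle of \cite{LP}, a vector bundle $\F$ of rank $\chi(\omega_X)$ on $\PP^{q-1}$. It is $0$-regular in the sense of Castelnuovo--Mumford, and it does not split when $q\ge d+2$. The conjecture in \cite{LP} was motivated by the expectation that non-split bundles of very small rank do not exist. That is an open problem, and we replace it by two opposite estimates for a numerical invariant.

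Let $\E$ be a bundle of rank $r\le n$ on $\PP^n$. Denote by $a_1\ge\dots\ge a_r$ its splitting type on a general line, and by $x_1,\dots,x_r\in\CC$ its Chern roots, so that $\sum c_j(\E)t^j=\prod(1+x_it)$. Put
\[
\delta(\E)=\sum a_i^2-\sum x_i^2,\qquad \rho(\E)=\max\{a_1,|x_1|,\dots,|x_r|\}.
\]
The first estimate holds for all regular bundles of small rank.

\begin{theoremalpha}\label{C}
If $\E$ is $0$-regular of rank $r\ge2$ on $\PP^n$, and $n\ge12r$, then
\[
\delta(\E)\ \le\ \frac{r^3}{12}+3\pi^2r\Big(1+\frac{r\rho(\E)}{n}\Big)^2 .
\]
\end{theoremalpha}

\noindent
The second estimate is geometric. The conormal spaces of the Albanese image give a family of lines dominating $\PP^{q-1}$. The bundle $\F$ has a trivial quotient on each line, and each line carries only $d$ focal points. If $r$ is small, this forces $\delta(\F)$ to be at least of order $\rho^2/d$, whereas Theorem \ref{C} allows only order $r^3\rho^2/n^2$.

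We do not expect the exponent in Theorem \ref{A} to be sharp. The examples in \S4 suggest the bound $q\le\chi(\omega_X)+2$, which we have not been able to prove. We do obtain a linear bound, and hence the optimal order of growth, unless the geometric genus is exponentially large.

\begin{theoremalpha}\label{D}
There is an absolute constant $\varepsilon>0$ such that every $X$ as in Theorem \ref{A} satisfies
\[
\chi(\omega_X)\ge\varepsilon q\qquad\text{or}\qquad p_g(X)\ge e^{\varepsilon q}.
\]
The first alternative holds if $\Lambda^dH^0(X,\Omega^1_X)\to H^0(X,\omega_X)$ is surjective.
\end{theoremalpha}

The closest earlier result is \cite[Proposition 3.10]{LP}, whose proof is credited there to Coand\u a: if $\chi(\omega_X)=2$ and $q\ge5$, then $q-d\le 1$. For surfaces, equality in the Castelnuovo--de Franchis inequality was excluded for $q=5$ in \cite{MPP1}, and very recently for $q\ge6$ by Du--Ling \cite{DL}. Other inequalities among Hodge numbers appear in \cite{Lo}, \cite{MPP2} and \cite{GA}. We have not found in the literature a lower bound for $\chi(\omega_X)$ in this generality that tends to infinity with $d$ when $q-d$ is fixed.

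Several of our tools have a history. The invariant $\frac12\delta$ is that of Elencwajg--Forster \cite{EF}. In rank two, positivity of Segre classes was used to constrain Chern roots in \cite{Ra} and \cite{HS}. Our use of the Schwarzenberger integrality conditions resembles arguments in \cite{DR} and \cite[Appendix B]{Ha}. The lower bound for $p_g$ adapts Tur\'an's power sum method \cite{Tu}, and the upper bound uses the prolongation property of fundamental forms, as in \cite{GH}.

In \S1 we recall the BGG bundle and bound its number of sections from above. Regular bundles are studied in \S2, where Theorem \ref{C} is proved. The estimate coming from focal points occupies \S3, and the remaining statements are deduced in \S4.

\section{The BGG Bundle and the Conormal Map}

Except in \S2, we fix a holomorphic map $f:X\to A$ to a complex torus, and $q$ now denotes $\dim A$. We assume:
\begin{itemize}
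\item[(H)] $q\ge d+2$, and $H^i(X,\omega_X\otimes f^*\alpha)=0$ for all $i>0$ and all $\alpha$ in a punctured neighborhood of the origin of $\Pic^0(A)$.
\end{itemize}
Write
\[
c=q-d,\quad n=q-1,\quad r=\chi(\omega_X),\quad V=H^0(A,\Omega_A^1),\quad P_j=H^0(X,\Omega_X^j),
\]
and let $\PP\cong\PP^n$ be the space of lines in $V$. The case $i=d$ of (H) shows that $f^*:V\to P_1$ is injective.

By \cite[\S3]{GL2}, for small $v\in H^1(X,\OO_X)$ the cohomology of the line bundle $\exp(v)$ is that of the complex $(H^*(X,\OO_X),\cup\, v)$. Using Serre duality and Hodge symmetry, we see from (H) that $(P_\bullet,\wedge\, w)$ is exact in degrees $<d$ for every non-zero $w\in V$. Hence there is an exact sequence
\begin{equation}\label{res}
0\to\OO_\PP(-d)\otimes P_0\to\cdots\to\OO_\PP(-1)\otimes P_{d-1}\to\OO_\PP\otimes P_d\to\F\to0
\end{equation}
with $\F$ locally free of rank $r$. Up to complex conjugation, this is the BGG bundle of \cite{LP}. Its fibre at $[w]$ is $P_d/(w\wedge P_{d-1})$. The resolution shows that $\F$ is $0$-regular and that $H^0(\F)=P_d$.

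\begin{lemma}\label{nonreal}
If $r\le n$, then the Chern roots of $\F$ are not all real.
\end{lemma}

\begin{proof}
Since $d<n$, \eqref{res} gives $\chi(\F(-1))=0$ and $\chi(\F(-c))=\pm1$. Suppose that the $x_i$ are real. They are then non-negative, because $\F$ is globally generated and so has non-negative Chern classes. By Riemann--Roch, $\sum\binom{x_i+n-1}{n}=\chi(\F(-1))=0$, so all $x_i$ vanish. But then $\chi(\F(-c))=r\binom{n-c}{n}=0$, a contradiction.
\end{proof}

\begin{lemma}\label{wedge}
If $W\subseteq V$ has dimension $k$, with $1\le k\le d$, then $\Lambda^kW\to P_k$ is injective. In particular $f$ is generically finite onto its image.
\end{lemma}

\begin{proof}
On $\PP(W)=\PP^{k-1}$ there is an exact sequence
\[
0\to\OO(-k)\otimes P_0\to\cdots\to\OO(-1)\otimes P_{k-1}\to\mathcal C\to0
\]
with $\mathcal C\subseteq\OO\otimes P_k$. It induces an isomorphism $H^0(\mathcal C)\cong H^{k-1}(\OO(-k))$. The Koszul complex of $W$ maps to this sequence, by the identity on $\OO(-k)$, and induces $\Lambda^kW\cong H^{k-1}(\OO(-k))$. So $\Lambda^kW\to H^0(\mathcal C)\subseteq P_k$ is injective.
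\end{proof}

Choose a small ball $U\subseteq X$ with coordinates $z_1,\dots,z_d$ such that $V$ has a basis $dz_1,\dots,dz_d,d\varphi_1,\dots,d\varphi_c$, with $\varphi_j$ holomorphic on $U$. Define the \emph{conormal map}
\[
\Phi:U\times\CC^c\to V,\qquad \Phi(z,t)=\sum_jt_j\Big(d\varphi_j-\sum_i\frac{\partial\varphi_j}{\partial z_i}(z)\,dz_i\Big).
\]
The form $\Phi(z,t)$ vanishes at $z$, and its local primitive has Hessian $H(z,t)=\sum t_j\operatorname{Hess}\varphi_j(z)$ there. Up to sign, the Jacobian determinant of $\Phi$ is
\[
\Delta(z,t)=\det H(z,t).
\]
It is homogeneous of degree $d$ in $t$, and its zeros are the \emph{focal points}. The next fact is known in the projective case \cite{We}.

\begin{lemma}\label{dominant}
The function $\Delta$ is not identically zero.
\end{lemma}

\begin{proof}
Lift $f$ to $\tilde f:U\to V^\vee$. The one-form $\langle\Phi,d\tilde f\rangle$ vanishes on $U\times\CC^c$. Differentiating, we find that $d\tilde f(\ker d\Phi)$ annihilates $\operatorname{im}d\Phi$.

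Suppose that the maximal rank of $\Phi$ is $q-k<q$. Near a point of maximal rank, the image of $\Phi$ is a manifold and its fibres have dimension $k$. As $t$ is constant on a fibre, $\tilde f$ embeds the fibre in $V^\vee$. The tangent spaces of the embedded fibre all equal the annihilator of one tangent space of the image, so it is an open piece of an affine subspace. Taking Zariski closures, we see that $Y=f(X)$ contains a translate of a non-zero subtorus through each point of a non-empty open subset. There are only countably many subtori, so $Y$ is invariant under one of them, say $K\ne0$.

Now $Y/K\subseteq A/K$ has dimension $d'<d$ and codimension $c$. Hence $d'+1$ independent forms on $A/K$ have vanishing wedge product on $X$, against Lemma \ref{wedge}.
\end{proof}

We now show that the canonical forms on $X$ satisfy many differential equations of order at most $2r$, and deduce a bound for their number.

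\begin{proposition}\label{jets}
One has $r\ge2$. Moreover, with $\nu=\lceil d/2r\rceil$ and $c_1=c_1(\F)$,
\[
p_g(X)\ \le\ (2r)^\nu\binom{c_1+r+d-\nu}{d-\nu}.
\]
\end{proposition}

\begin{proof}
Identify $P_d$ with a space of functions on $U$ by dividing by $dz=dz_1\wedge\dots\wedge dz_d$. Let $\mathcal D_m$ be the sheaf of differential operators of order $\le m$. Fix a point $z\in U$ at which all the maps $\mathcal D_m\to P_d^\vee\otimes\OO_U$ have maximal rank, and such that $\Delta(z,t_0)\ne0$ for some $t_0$.

Let $S=\operatorname{Sym}(T_zX)=\CC[\zeta_1,\dots,\zeta_d]$. Let $J_m\subseteq S_m$ consist of the symbols at $z$ of those $L\in\mathcal D_m$ such that $(Lh)(z)=0$ for all $h\in P_d$. Since the rank is constant near $z$, every such $L$ agrees at $z$ with an operator that annihilates $P_d$ near $z$. Composing with vector fields shows that $J=\bigoplus J_m$ is an ideal. The space $(S/J)_m$ is dual to the space of initial forms of degree $m$ at $z$ of elements of $P_d$. Thus $p_g(X)=\dim S/J$.

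\emph{Step 1: for $t\neq0$, the matrix $H(z,t)$ has corank at most $r-1$.}
Write $w=\Phi(z,t)=d\varphi$, and let $\kappa$ be the corank. The space $\OO_z/(\mathfrak m_z^2,\partial_1\varphi,\dots,\partial_d\varphi)$ has dimension $1+\kappa$, and the natural map from $P_d$ to it kills $w\wedge P_{d-1}$. It suffices to see that this map is onto. Write $\Phi(z,t_0)=d\varphi_0$. Then the image of $\Lambda^dV$ in $P_d$ contains the functions $1,\partial_1\varphi_0,\dots,\partial_d\varphi_0$, which span $\OO_z/\mathfrak m_z^2$.

\emph{Step 2: if $H=H(z,t)$ is invertible and $Q(\zeta)=\zeta^{T}H^{-1}\zeta$, then $Q^r\in J$.}
Choose Morse coordinates $y_i$ centered at $z$, so that $w=\Phi(z,t)=\sum y_i\,dy_i$. Put $\Box=\sum\partial^2/\partial y_i^2$ and $\lambda_k(h\,dy)=(\Box^kh)(0)$. (These functionals are the coefficients of the stationary phase expansion.) Every $\beta\in P_{d-1}$ is closed, so $w\wedge\beta=(\sum y_i\beta_i)\,dy$ with $\sum\partial\beta_i/\partial y_i=0$. It follows that
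\[
\Box^k\Big(\sum y_i\beta_i\Big)=\sum y_i\,\Box^k\beta_i ,
\]
and hence $\lambda_k(w\wedge\beta)=0$. So $\lambda_0,\dots,\lambda_r$ are functionals on the $r$-dimensional space $P_d/(w\wedge P_{d-1})$, and they satisfy a linear relation. Its last non-zero term shows that $Q^k\in J$ for some $k\le r$.

\emph{Step 3: $J$ contains a regular sequence of $\nu$ forms of degree $2r$.}
Since $c\ge2$, we may choose $t_1$ independent of $t_0$. Take a basis in which $H(z,t_0)$ is the identity, and let $M$ be the symmetric matrix $H(z,t_1)$. By Step 1, every eigenspace of $M$ has dimension at most $r-1$. Therefore $r\ge2$, and the minimal polynomial $p$ of $M$ has degree $m\ge d/(r-1)$. The quadrics $Q_\tau=\zeta^T(1+\tau M)^{-1}\zeta$, for small $\tau$, have common zero locus
\[
Z=\{\zeta\mid\zeta^TM^k\zeta=0\text{ for all }k\ge0\}.
\]
The ring $\CC[T]/(p)$ has finitely many minimal ideals, and each is spanned by an element $u$ for which $u(M)$ is a non-zero symmetric matrix. So we can choose $\zeta_0$ such that the functional $u\mapsto\zeta_0^Tu(M)\zeta_0$ vanishes on no non-zero ideal. If $u(M)\zeta_0\in Z$, then this functional vanishes on the ideal $(u^2)$, so $p$ divides $u^2$. Consequently $\{u(M)\zeta_0\mid\deg u<m/2\}$ is a linear space of dimension $\lceil m/2\rceil\ge\nu$ that meets $Z$ only at the origin. Thus $Z$ has codimension at least $\nu$, and $\nu$ general linear combinations of the $Q_\tau^r$ form a regular sequence.

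\emph{Step 4: $(S/J)_m=0$ for $m\ge c_1+r$.}
Suppose that $(S/J)_m\ne0$. As $J$ is an ideal, there are $h_0,\dots,h_m\in P_d$ vanishing at $z$ to orders exactly $0,\dots,m$. The map $U\times\PP^{c-1}\to\PP$ induced by $\Phi$ is a local isomorphism at $(z,[t_0])$. So the $h_i$ become functions near $[\Phi(z,t_0)]$, and their restrictions to a general line $L$ through this point are linearly independent. The restriction of $h_i$ depends only on the image of $h_i$ in $H^0(L,\F|_L)$, a space of dimension $c_1+r$. Hence $m+1\le c_1+r$.

By Step 3, the Hilbert series of $S/J$ is bounded termwise by
\[
(1+T+\dots+T^{2r-1})^\nu(1-T)^{-(d-\nu)}.
\]
Summing the coefficients in degrees $\le c_1+r$ gives the assertion.
\end{proof}

\section{Regular Bundles of Small Rank}

In this section $\E$ is any $0$-regular bundle of rank $r\ge2$ on $\PP^n$, with $n\ge12r$. We keep the notation $a_i$, $x_i$, $\delta$, $\rho$ of the Introduction, and assume that $\rho>0$, since otherwise there is nothing to prove. Write $x_i=\xi_i+\sqrt{-1}\,\eta_i$, with $\xi_1$ the largest real part. Global generation gives $a_i\ge0$ and $c_j(\E)\ge0$, and hence $\xi_1\ge0$.

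Put $b_k(T)=\binom{T+k-1}{k}$ and $x_I=\sum_{i\in I}x_i$. The exterior powers of $\E$ are $0$-regular \cite[\S1.8]{La}, and so are their restrictions to linear subspaces. Riemann--Roch therefore gives
\begin{equation}\label{RR}
\sum_{|I|=j}b_k(x_I)\ =\ h^0\big(\PP^k,\Lambda^j\E(-1)|_{\PP^k}\big)\qquad(0\le k\le n).
\end{equation}

Call $j$ a \emph{break} if $j\in\{0,r\}$ or $a_j-a_{j+1}\ge2$. We use the Grauert--M\"ulich--Spindler theorem in the following form \cite[II, Theorem 2.1.4]{OSS}: for each break $j$ there is a saturated subsheaf $\E_j\subseteq\E$ which is a subbundle along a general line $L$, and restricts there to $\bigoplus_{i\le j}\OO_L(a_i)$. Its determinant gives a non-zero map
\begin{equation}\label{det}
\OO(A_j)\to\Lambda^j\E,\qquad A_j=a_1+\dots+a_j .
\end{equation}
The breaks divide $\{1,\dots,r\}$ into blocks. Let $\mu_i$ be the average of the $a_l$ over the block containing $i$.

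\subsection*{Location of the Chern roots}
The idea is to pass from the polynomials in \eqref{RR} to exponentials. Set
\[
\sigma=\frac{n}{3(n+r\rho)},\qquad \prod_{i=1}^r\big(1+Te^{sx_i}\big)=\sum_{j=0}^rE_j(s)\,T^j .
\]

\begin{lemma}\label{roots}
\begin{enumerate}
\item[(i).] For $0\le s\le\sigma$ one has $E_j(s)>0$ for every $j$, and $E_j(s)\ge e^{sA_j}$ for every break $j$.
\item[(ii).] $|\eta_i|<\pi/\sigma$ for every $i$.
\item[(iii).] $\rho\le\xi_1+7r+6r^2\rho/n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i). Let $\tau=1-e^{-s}\le\sigma$, so that $e^{sy}=\sum_{k\ge0}b_k(y)\tau^k$. If $|y|\le r\rho$, then
\[
\Big|\sum_{k>n}b_k(y)\tau^k\Big|\ \le\ 3^{-n}(1-3\sigma)^{-r\rho}\ =\ 3^{-n}\Big(1+\frac n{r\rho}\Big)^{r\rho}\ \le\ (e/3)^n\ <\ 3^{-r}.
\]
Apply this to each $y=x_I$ in $E_j(s)=\sum_{|I|=j}e^{sx_I}$. By \eqref{RR} the terms with $k\le n$ contribute non-negatively, and the term $k=0$ contributes $\binom rj$. Hence $E_j(s)>0$.

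Suppose that $j$ is a break with $0<j<r$. Restricting \eqref{det} to a general $\PP^k$, we see that \eqref{RR} is at least $b_k(A_j)$. For $k=0$ it is at least $b_0(A_j)+1$. Therefore
\[
E_j(s)\ \ge\ e^{sA_j}+1-(2^r+1)3^{-r}\ \ge\ e^{sA_j}.
\]
For $j=0$ and $j=r$ one has $E_j(s)=e^{sA_j}$.

(ii). A polynomial with positive coefficients has no positive root. So by (i), no $e^{sx_i}$ with $0\le s\le\sigma$ is a negative real number.

(iii). If $j$ is the first positive break, then $e^{\sigma j\mu_1}\le E_j(\sigma)\le r^je^{\sigma j\xi_1}$. Thus
\[
a_1\ \le\ \mu_1+r\ \le\ \xi_1+r+(\log r)/\sigma .
\]
If $\xi_i\ge0$, then $|x_i|\le\xi_1+\pi/\sigma$. If $\xi_i<0$, note that $-x_i$ is a root of $\sum c_j(\E)T^{r-j}$. This polynomial has non-negative coefficients, and so has no non-zero root with $|\arg T|<\pi/r$. It follows that $|x_i|\le|\eta_i|/\sin(\pi/r)\le\pi r/2\sigma$. In all cases we get $\rho\le\xi_1+r+2r/\sigma$, which is the assertion.
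\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
For every real $u$, Lemma \ref{roots}(i) gives
\[
\prod_i\big|1+e^{\sigma x_i-u}\big|=\sum_jE_j(\sigma)e^{-ju}\ \ge\ \max_{j\text{ a break}}e^{\sigma A_j-ju}=\exp\sum_i(\sigma\mu_i-u)_+ .
\]
Take logarithms, subtract $\sum(\sigma\xi_i-u)_+$ from both sides, and integrate over $u\in\mathbf R$. On the left we use that, for $x=\xi+\sqrt{-1}\,\eta$ with $|\eta|<\pi$,
\[
\int_{\mathbf R}\big(\log|1+e^{x-u}|-(\xi-u)_+\big)\,du=2\sum_{k\ge1}(-1)^{k-1}\frac{\cos k\eta}{k^2}=\frac{\pi^2}6-\frac{\eta^2}2 .
\]
On the right we use $\sum\mu_i=\sum\xi_i=c_1(\E)$. The result is
\[
\frac{\pi^2r}6-\frac{\sigma^2}2\sum\eta_i^2\ \ge\ \frac{\sigma^2}2\Big(\sum\mu_i^2-\sum\xi_i^2\Big).
\]
Since $\sum x_i^2=\sum\xi_i^2-\sum\eta_i^2$, this says that
\[
\sum\mu_i^2-\sum x_i^2\ \le\ \frac{\pi^2r}{3\sigma^2}\ =\ 3\pi^2r\Big(1+\frac{r\rho}n\Big)^2 .
\]
Finally, within a block one has $|a_i-a_l|\le|i-l|$. So a block of size $m$ contributes $\frac1m\sum_{i<l}(a_i-a_l)^2\le m^3/12$ to $\sum a_i^2-\sum\mu_i^2$, and the total is at most $r^3/12$.
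\end{proof}

\subsection*{Small roots and large roots}
We show next that small Chern roots are integers, and that a large one forces $\E$ to have many sections.

\begin{lemma}\label{integral}
If $n\ge100r$ and $|x_i|\le n/6$ for all $i$, then the $x_i$ are integers.
\end{lemma}

\begin{proof}
Let $m=\lfloor(n-r)/2\rfloor$ and $g(T)=\binom{T+m}{2m+1}$. The product formula for $\sinh$ gives
\[
|g(x)|\ \le\ \frac{(m!)^2}{(2m+1)!}\,|x|\prod_{k=1}^m\Big(1+\frac{|x|^2}{k^2}\Big)\ \le\ 4^{-m}e^{\pi|x|}.
\]
For $0\le j<r$, the polynomial $gb_j$ is integer-valued of degree at most $n$, so it is an integral combination of $b_0,\dots,b_n$. By \eqref{RR}, $\sum_ig(x_i)b_j(x_i)$ is an integer. As $|b_j(x_i)|\le n^j/j!\le(en/r)^r$, its absolute value is at most
\[
2r\,(2en/r)^r\,2^{-n}e^{\pi n/6}\ \le\ 2r\,e^{-n/10}\ <\ 1 .
\]
Hence $\sum_ig(x_i)p(x_i)=0$ for every polynomial $p$ of degree $<r$. By interpolation, $g(x_i)=0$ for all $i$.
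\end{proof}

For real $y\ge0$ write $B(y)=\binom{y+n}{n}=\prod_{j=1}^n(1+y/j)$, and put $R=3\rho+2n$.

\begin{lemma}\label{turan}
If $\xi_1\ge2r$, then $h^0(\E)\ge B(\xi_1-2r)/(rR^{2r-1})$.
\end{lemma}

\begin{proof}
The numbers $\sum_ib_k(x_i)$, for $0\le k\le n$, are non-negative, and their sum is $\chi(\E)=h^0(\E)$. Fix $N\le n-r+1$. From $Tb_k=(k+1)b_{k+1}-kb_k$ we obtain
\[
\Big|\sum_ix_i^jb_N(x_i)\Big|\ \le\ (2n)^jh^0(\E)\qquad(0\le j<r).
\]
Let $F(T)=\prod(T-x_i)$ and $\Psi_N(\zeta)=\sum_ib_N(x_i)/(\zeta-x_i)$. Substitute $T=x_i$ in the identity
\[
\frac{F(\zeta)-F(T)}{\zeta-T}=\sum_{j=1}^r\ \prod_{l<j}(\zeta-x_l)\prod_{l>j}(T-x_l),
\]
multiply by $b_N(x_i)$, and sum over $i$. This yields
\begin{equation}\label{psi}
|F(\zeta)\Psi_N(\zeta)|\ \le\ h^0(\E)\sum_{j=1}^r\ \prod_{l<j}|\zeta-x_l|\prod_{l>j}(2n+|x_l|).
\end{equation}
So far we have not used the hypothesis on $\xi_1$.

Now take $N=n-r+1$. One of the $r$ numbers $\xi_1-1,\xi_1-3,\dots,\xi_1-2r+1$ is at distance at least $1$ from every $\xi_i$; call it $\beta$. Consider the rectangle
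\[
\beta\le\operatorname{Re}\zeta\le\rho+1,\qquad|\operatorname{Im}\zeta|\le\rho+1 .
\]
It contains $x_1$, and $|b_N(\zeta)|\ge b_N(\beta)>0$ on it. Its boundary $\Gamma$ has length at most $2\pi R$. On $\Gamma$ we have $|F|\ge1$, and so $|\Psi_N|\le rR^{r-1}h^0(\E)$ by \eqref{psi}. The integral $\frac1{2\pi\sqrt{-1}}\int_\Gamma(\Psi_N/b_N)\,d\zeta$ counts the $x_i$ inside the rectangle. Therefore $1\le rR^rh^0(\E)/b_N(\beta)$. It remains to note that
\[
b_N(\beta)\ \ge\ B(\beta-1)/R^{r-1}\ \ge\ B(\xi_1-2r)/R^{r-1}.\qedhere
\]
\end{proof}

\section{An Inequality from Focal Points}

We return to the BGG bundle, and bound $\delta(\F)$ from below. First we recall a standard estimate (compare \cite{EF}).

\begin{lemma}\label{line}
Let $\G$ be a torsion-free sheaf on $\PP^m$, $m\ge2$, which is locally free along a line $L$. Suppose that $\G|_L$ has a filtration with quotients $\OO_L(u_i)$. Then
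\[
h^0(\G(t))\ \le\ \sum_ih^0\big(\OO_{\PP^m}(u_i+t)\big)\qquad\text{for all }t.
\]
If $m=2$, then $2\ch_2(\G)\le\sum u_i^2$.
\end{lemma}

\begin{proof}
Filter sections by their order of vanishing along $L$. This gives
\[
h^0(\G(t))\le\sum_i\sum_{j\ge0}h^0\big(\OO_L(u_i+t)\otimes\I_L^j/\I_L^{j+1}\big)=\sum_ih^0\big(\OO_{\PP^m}(u_i+t)\big).
\]
For $m=2$, take $t\gg0$ and apply Riemann--Roch.
\end{proof}

Assume that $r\le n$. Let $a_1\ge\dots\ge a_r$ be the generic splitting type of $\F$, and let $\F_k\subseteq\F$ be the subsheaf attached to a break $k$, as in \S2.

\begin{proposition}\label{focal}
If $H^0(\F_k)\ne0$, then
\[
\delta(\F)\ \ge\ a_k+\frac{a_k^2}{d}.
\]
\end{proposition}

\begin{proof}
The plan is to restrict $\F$ to a plane containing a conormal line, and to perform repeated elementary transformations along that line.

Let $\gamma:U\times\PP^{c-1}\to\PP$ be the map induced by $\Phi$. Since $\Phi(z,t)$ vanishes at $z$, the rule $h\,dz\mapsto h(z)$ defines a map
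\[
\ev:\gamma^*\F\to\OO_{U\times\PP^{c-1}} .
\]
By hypothesis $\F_k$ has a non-zero section $h\,dz\in P_d$. Using Lemma \ref{dominant}, choose $(z,t)$ such that $h(z)\ne0$, $\Delta(z,t)\ne0$, and $o=\gamma(z,[t])$ lies on a line $L$ along which $\F$ and $\F_k$ have their generic behavior. Choose a line in $\{z\}\times\PP^{c-1}$ through $(z,[t])$. We identify it with its image $\ell\subset\PP$, which is again a line. Moving $L$ through $o$, we may assume that $L\ne\ell$. Let $\Pi$ be the plane spanned by $\ell$ and $L$, and let $v\in V$ represent a point of $L$ other than $o$.

The constant vector field $\partial_v$ on $V$ lifts through $\Phi$ to a meromorphic vector field on $U\times\CC^c$. By Cramer's rule, its product $D$ with $\Delta$ is holomorphic. Moreover $D$ raises the degree of homogeneity in $t$ by $d-1$. For a local analytic section $s$ of $\F$, regard $\ev(\gamma^*s)$ as a function of $(z,t)$, homogeneous of degree $0$ in $t$. We obtain $\CC$-linear maps of sheaves
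\[
\theta_j:\F\to\OO_\ell\big(j(d-1)\big),\qquad\theta_j(s)=D^j\ev(\gamma^*s)\big|_\ell .
\]
Put $\K_m=\bigcap_{j<m}\ker\theta_j$. By the Leibniz rule and induction, $\K_m$ is a coherent subsheaf of $\F$, and $\theta_m$ is $\OO_\PP$-linear on it. Since $D$ kills the linear forms vanishing on $\Pi$, we have $\I_\Pi\F\subseteq\K_m$. Define
\[
\G_m=\K_m/\I_\Pi\F\ \subseteq\ \F|_\Pi .
\]

Near $o$ we can invert $\gamma$, and $\ev$ becomes a surjection $\F\to\OO_\PP$. As $\Delta$ is a unit there, $\G_m$ is locally the inverse image of $y^m\OO_\Pi$, where $y$ is an equation of $\ell$ in $\Pi$. In particular $\G_j/\G_{j+1}$ is a \emph{non-zero} subsheaf of $\OO_\ell(j(d-1))$. On $\Pi$ one has $\ch_2\OO_\ell(u)=u-\frac12$, so
\begin{equation}\label{ch}
2\ch_2(\G_m)\ \ge\ \sum x_i^2-m(m-1)(d-1)+m .
\end{equation}

The same local description shows that $\G_m$ is locally free along $L$, and that $\G_m|_L$ is the kernel of $\F|_L\to\OO_L/(y^m)$. Because $h(z)\ne0$, some summand $\OO_L(a_i)$ with $i\le k$ maps onto $\OO_L/(y^m)$. Hence $\G_m|_L$ is an extension of $\bigoplus_{l\ne i}\OO_L(a_l)$ by $\OO_L(a_i-m)$. By Lemma \ref{line},
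\[
2\ch_2(\G_m)\ \le\ \sum a_l^2-2ma_i+m^2 .
\]
Together with \eqref{ch} and $a_i\ge a_k$, this gives
\[
\delta(\F)\ \ge\ 2ma_k-m(m-1)d\qquad\text{for every }m\ge1 .
\]
Write $a_k=jd+u$ with $0\le u<d$, and take $m=j+1$. The right-hand side becomes $(j+1)(jd+2u)$, which is at least $a_k+a_k^2/d$.
\end{proof}

\section{Bounds for the Irregularity}

\subsection*{The cubic bound}
We prove Theorem \ref{A} under the weaker hypothesis of \S1.

\begin{theorem}\label{general}
If $f:X\to A$ satisfies \textnormal{(H)}, then $\dim A\le1000\,\chi(\omega_X)^3$.
\end{theorem}

\begin{proof}
Suppose on the contrary that $n\ge1000r^3$. We know that $r\ge2$, and we apply \S2 to $\E=\F$. Lemmas \ref{nonreal} and \ref{integral} give
\begin{equation}\label{big}
\rho>n/6,\qquad\text{and hence}\qquad r\le0.0015\,\rho .
\end{equation}
As $6r^2/n\le0.003$, Lemma \ref{roots}(iii) shows that $\xi_1-2r\ge0.9\rho$. Since $R=3\rho+2n\ge r^2$, Lemma \ref{turan} then yields
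\begin{equation}\label{lower}
p_g(X)\ \ge\ r\,B(0.9\rho)\,R^{-2r}.
\end{equation}

\emph{Step 1: $\log R<n/50r$.}
We have $c_1+r\le r(\rho+1)\le2r\cdot0.9\rho$, and $n-d+\nu\ge n/2r$. So Proposition \ref{jets} gives
\[
p_g(X)\ \le\ (2r)^n\prod_{j=1}^{d-\nu}\Big(1+\frac{0.9\rho}j\Big)\ \le\ (2r)^nB(0.9\rho)\Big(1+\frac{0.9\rho}n\Big)^{-n/2r}.
\]
Compare this with \eqref{lower}, using $1+0.9\rho/n\ge R/4n$. We find $(R/4n)^{n/2r}\le(2r)^nR^{2r}$, that is,
\[
\Big(1-\frac{4r^2}n\Big)\log R\ \le\ \log4n+2r\log2r .
\]
Hence $\log R\le2\log4n+4r^2$. Now $4r^2\le n/250r$, and since $n\ge8000$ we also have $2\log4n\le n^{2/3}/10\le n/100r$. This proves the claim.

\emph{Step 2: there is a break $k\ge1$ with $H^0(\F_k)\ne0$ and $a_k\ge\rho/2$.}
Let $k$ be the smallest break such that $a_i\le0.6\rho$ for all $i>k$. Suppose that $H^0(\F_k)=0$. Then Lemma \ref{line}, applied to $\F/\F_k$, gives $p_g(X)\le rB(0.6\rho)$. By \eqref{lower} and \eqref{big},
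\[
R^{2r}\ \ge\ \frac{B(0.9\rho)}{B(0.6\rho)}\ \ge\ \Big(\frac{0.9\rho+n}{0.6\rho+n}\Big)^n\ \ge\ \Big(\frac{23}{22}\Big)^n\ >\ e^{n/25},
\]
contradicting Step 1. So $H^0(\F_k)\ne0$, and in particular $k\ge1$. By minimality of $k$, the block ending at $k$ begins with a number larger than $0.6\rho$. Thus $a_k>0.6\rho-r\ge\rho/2$.

\emph{Step 3.}
Proposition \ref{focal} and Theorem \ref{C} now give
\[
\frac\rho2+\frac{\rho^2}{4n}\ \le\ \delta(\F)\ \le\ \frac{r^3}{12}+60r+\frac{60r^3\rho^2}{n^2}\ \le\ 16r^3+0.06\,\frac{\rho^2}n .
\]
But $16r^3<\rho/10$ by \eqref{big}. This contradiction completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A} and Corollary \ref{B}]
If $X$ has no irregular fibrations, then the origin is an isolated point of each locus $\{\alpha\in\Pic^0(X)\mid H^i(\omega_X\otimes\alpha)\ne0\}$ with $0<i\le d$; see \cite[Theorem 0.1]{GL2} or \cite[Proposition 1.5]{LP}. So in Theorem \ref{A} the Albanese map satisfies (H).

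In Corollary \ref{B}, the map $f:X\to A$ to the ambient abelian variety is generically finite. The loci $\{\alpha\in\Pic^0(A)\mid H^i(\omega_X\otimes f^*\alpha)\ne0\}$ with $i>0$ are therefore finite unions of translates of proper subtori (\cite{GL1}, \cite{GL2}; see \cite[\S1]{EL}). Since $A$ is simple they are finite, and (H) holds.
\end{proof}

\subsection*{Linear bounds and examples}

\begin{proof}[Proof of Theorem \ref{D}]
Suppose that $r<\varepsilon q$ and $p_g(X)<e^{\varepsilon q}$, with $\varepsilon$ small. Then $n\ge100r$, and $q>2/\varepsilon$. By Lemmas \ref{nonreal} and \ref{integral}, we will have a contradiction once we show that $|x_i|\le n/8$ for all $i$.

By the extremal property of Chebyshev polynomials, the absolute value at $-2n$ of a real polynomial of degree $r$ is at most $134^r$ times its maximum modulus on $[n/16,n/8]$. Applying this to $\prod(T-|x_i|)$, we find $\beta$ in that interval such that
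\[
|F(\zeta)|\ \ge\ 134^{-r}\prod_i(2n+|x_i|)\qquad\text{for }|\zeta|=\beta .
\]
Take $N=\lfloor n/64\rfloor$. By \eqref{psi}, $|\Psi_N|\le r\,134^rp_g(X)/2n$ on this circle, while $|b_N(\zeta)|\ge3^N$ for $|\zeta|\ge\beta$. The form $(\Psi_N/b_N)\,d\zeta$ has no residue at infinity. Integrating it over the circle, we see that the number of $x_i$ with $|x_i|>\beta$ is at most $r\,134^r\,3^{-N}p_g(X)$. This is less than $1$ when $\varepsilon$ is small enough, and the first assertion follows.

If $\Lambda^dV\to P_d$ is onto, then $p_g(X)\le\binom qc\le(eq/c)^c$. Moreover $c\le r$ by \cite[Theorem C]{LP}. Choose $0<\varepsilon'\le\varepsilon$ with $(e/\varepsilon')^{\varepsilon'}<e^\varepsilon$. Then $r<\varepsilon'q$ would violate both alternatives. So the second assertion holds after replacing $\varepsilon$ by $\varepsilon'$.
\end{proof}

\begin{example}[The hypotheses are needed]
A smooth theta divisor in a simple principally polarized abelian variety has no irregular fibrations, and has $\chi(\omega_X)=1$ and $q=d+1$, with $d$ arbitrary. A product of two such divisors has $\chi(\omega_X)=1$ and $q=d+2$, but carries irregular fibrations.
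\end{example}

\begin{example}[The expected bound]
Let $C$ be a curve of genus $g\ge3$ with simple Jacobian, and let $X=\operatorname{Sym}^{g-2}C$. Then $X$ has no irregular fibrations, $q=g=d+2$, and
\[
\chi(\omega_X)=\binom{g-1}{g-2}=q-1 .
\]
So the exponent in Theorem \ref{A} cannot be lowered below $1$. Schoen's surfaces \cite{Sc} have $q=4$, $\chi(\omega_X)=2$, and no irrational pencil of genus at least two, so they satisfy (H). The best conceivable form of Theorem \ref{general} of the shape $q\le\chi(\omega_X)+\text{const}$ is therefore $q\le\chi(\omega_X)+2$. Whether this holds remains open.
\end{example}

\end{document}
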